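# Greatest Lower Bounds on Ricci Curvature for Fano Complete Intersections

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth complete intersection of $c\ge2$ quadrics of dimension $n\ge 2c$ is K-stable, and so carries a Kähler–Einstein metric. We also prove K-stability for smooth Fano complete intersections of any multidegree and index at most $n/2$, provided the lines through each point form a family of the expected dimension. The method replaces an arbitrary divisorial valuation by a monomial valuation on a tangent space. This turns K-stability into a question of invariant theory about the lines through one point.

## 1. Introduction

A Fano manifold need not admit a Kähler–Einstein metric. How close it comes to doing so is measured by the following invariant, studied in [Sz].

**Definition 1.** For a Fano manifold $X$, set
$$R(X)=\sup\{t\le 1:\ \mathrm{Ric}(\omega)\ge t\omega\text{ for some Kähler form }\omega\in2\pi c_1(X)\}.$$

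Li [L1] computed $R(X)$ for toric manifolds, and Cable [Ca] did so for torus actions of complexity one. In both cases the symmetry leaves only a few degenerations to test. Smooth complete intersections lie at the other extreme, since they usually have no symmetry at all. It is expected that every smooth Fano complete intersection other than a linear space or a quadric is K-stable; see [CDD] and [XZ].

The general member of each family is K-stable, by Campo, DeVleming and Duarte Guerreiro [CDD]. Much less is known for *all* smooth members. For hypersurfaces see [F2, AZ1, AZ2, LX]. In higher codimension the known cases include:

- intersections of two quadrics [AGP];
- intersections of three quadrics in $\mathbb P^6$ [AZ2];
- index one in dimension at least ten times the codimension [Zh];
- index one hypersurfaces in a quadric [Hu].

Throughout, $X\subset\mathbb P^{n+c}$ is a smooth Fano complete intersection of dimension $n\ge 2$ and multidegree $d_1,\dots,d_c\ge2$. We put $L=\mathcal O_X(1)$, $e=\sum(d_i-1)$ and $r=n+1-e$, so that $-K_X=rL$. We call $p\in X$ *regular* if the lines in $X$ through $p$ form a family of the expected dimension $r-2$. For $r=1$ this means that there are no such lines.

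**Theorem 1.1.** *Let $X$ be a smooth complete intersection of $c\ge2$ quadrics. If $n\ge2c-1$, then $R(X)=1$. If $n\ge2c$, then $X$ is K-stable and admits a Kähler–Einstein metric.*

Theorem 1.1 covers the indices $r>n/2$. The next result concerns the remaining indices and allows any multidegree. The invariants $A$ and $S$ are recalled in Section 2.

**Theorem 1.2.** *Let $v$ be a divisorial valuation on $X$ whose centre contains a regular point. Then*
$$A(v)\ge\tfrac{n+1}{2}\,S(v).$$
*In particular, suppose that every point of $X$ is regular. Then $R(X)\ge\min\{1,\frac{n+1}{2r}\}$, and $X$ is K-stable if $r\le n/2$.*

**Example 1.** Let $X$ be as in Theorem 1.1. Every point $p$ is regular by Lemma 4.1, and the basis constructed in Section 2 gives $S(\mathrm{ord}_p)=\frac{n+c}{n+1}$. Hence the stability threshold satisfies
$$1\le\delta(X)\le1+\frac{c(c-1)}{r(n+c)}.$$
For fixed $c$ the margin of stability is therefore $O(n^{-2})$, and a proof cannot afford to lose a constant factor.

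**Corollary 1.3.** *Let $Y\subset\mathbb P^{n+c}$ be a smooth nondegenerate variety of dimension $n\ge2c$ which is scheme-theoretically cut out by quadrics. Then $Y$ admits a Kähler–Einstein metric.*

**Remark 1.** These results do not settle the full conjecture. They leave open the case of index $r\le n/2$ when $X$ has irregular points. They also leave open the case of index $r>n/2$ when some $d_i\ge3$.

The sections we use in Section 2 are Pukhlikov's hypertangent divisors [P]. Refining a linear series by the order of vanishing at a point goes back to Abban and Zhuang [AZ1], and Cheltsov and Ross [CR] have recently used leading forms along a subvariety to a similar end. The point here is that, after such a refinement, only *monomial* valuations need to be tested. For quadrics we are then left with the Chow stability of a smaller smooth complete intersection. Benoist [B3] discusses the analogous question for Hilbert stability. We prove what we need in Section 3.

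## 2. Valuations and leading forms

Let $v=\mathrm{ord}_E$ be a divisorial valuation on $X$, with log discrepancy $A(v)$. Put $N_k=h^0(X,L^k)$ and
$$S(v)=\lim_{k\to\infty}\ \max\ \frac1{kN_k}\sum_i v(\tau_i),$$
where the maximum is over bases $(\tau_i)$ of $H^0(X,L^k)$. The limit exists by [BJ]. The stability threshold is $\delta(X)=\inf_vA(v)/(rS(v))$.

We use three known facts.

- $R(X)=\min\{1,\delta(X)\}$ [BBJ, CRZ].
- $X$ is K-stable if $A(v)>rS(v)$ for every $v$ [F1, L2].
- A K-stable Fano manifold is Kähler–Einstein [CDS, T].

Let $O\subset\mathbb C(X)$ be the valuation ring of $v$. Let $t$ be a uniformizer, and let $\kappa$ be an algebraic closure of the residue field. There is a tautological point $x\in X(O)$, whose reduction $\bar x\in X(\kappa)$ is the generic point of the centre of $v$.

Choose affine coordinates over $O$ centred at $x$. Expand the equations of $X$ into homogeneous parts,
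$$F_i=f_{i1}+\dots+f_{id_i}.$$
Since $X$ is smooth, we may take the coordinates to be $z_1,\dots,z_n$ together with $y_i=f_{i1}$. Let $\varphi_1,\dots,\varphi_e\in\kappa[z]$ be the reductions of the forms $f_{ij}(z,0)$ with $j\ge2$, ordered so that their degrees satisfy $m_1\le\dots\le m_e$. They cut out the lines through $\bar x$. If the centre of $v$ contains a regular point, they form a regular sequence, by semicontinuity of fibre dimension.

Put $\mathfrak a=(\varphi_1,\dots,\varphi_e)$ and
$$W_k=\bigoplus_j(\mathfrak a^{\,j-k})_j\subset\kappa[z],$$
where $\mathfrak a^l=\kappa[z]$ for $l\le0$.

**Definition 2.** Let $\theta\in\mathbb N^n$, and let $W\subset\kappa[z]$ be a finite-dimensional subspace. Substitute $z_i=t^{\theta_i}s_i$ in a basis of $W$. We write $\theta(W)$ for the least $t$-adic valuation of a maximal minor of the resulting matrix of coefficients.

This number does not change under linear changes of $s$ by $GL_n(\kappa[[t]])$. In particular, if $\theta_1\le\dots\le\theta_n$, it does not change under substitutions
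$$z_i\mapsto z_i+\sum_{j>i}a_{ij}z_j.\tag{1}$$
After a general substitution (1), the subspaces $\{z_1=\dots=z_l=0\}$ form a general flag.

**Proposition 2.1.** *Suppose that the centre of $v$ contains a regular point. Then, for a suitable choice of $z$, there are integers $0\le\theta_1\le\dots\le\theta_n$ such that*
$$\sum_i\theta_i=A(v),\qquad S(v)\le\limsup_{k\to\infty}\frac{\theta(W_k)}{k\dim W_k}.$$
*Moreover $\dim W_k=N_k$.*

*Proof.* Choose étale coordinates $u_1,\dots,u_n$ near the generic point of $E$ on a smooth model, with $E=\{u_1=0\}$. Define formal coordinates $s$ at $x$ by
$$u_1=u_1(x)(1+s_1),\qquad u_i=u_i(x)+s_i\quad(i>1).$$
The operators $u_1^{\alpha_1}\partial_u^\alpha$ do not decrease $v$. Hence every Taylor coefficient in $s$ of a function $g\in\mathbb C(X)$ has valuation at least $v(g)$.

The matrix $(\partial z_i/\partial s_j)(x)$ has entries in $O$, and its determinant has valuation $A(v)$. After changing $z$ and $s$ linearly by $GL_n(O)$, we may assume that
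$$z_i=t^{\theta_i}s_i+(\text{terms of order}\ge2),\qquad\sum\theta_i=A(v).$$
Such a change preserves the bound on Taylor coefficients. We will need no information about the terms of higher order.

For $1\le j<d_i$, the polynomial $f_{i1}+\dots+f_{ij}$ has degree $j$. On $X$ it vanishes to order $j+1$ at $x$, with leading form $-f_{i,j+1}(z,0)$. We thus obtain sections $g_a$ of $L^{m_a-1}$ over $O$ whose leading forms reduce to $\varphi_a$.

Let $\mathcal B$ be a monomial basis of $\kappa[z]/\mathfrak a$. Since $\varphi$ is a regular sequence, the products $b\varphi^\gamma$ with $b\in\mathcal B$ form a basis of $\kappa[z]$. Those with
$$\deg b+\sum_a\gamma_a(m_a-1)\le k\tag{2}$$
form a basis of $W_k$. Therefore
$$\sum_k\dim W_k\,q^k=\frac1{(1-q)^{n+1}}\prod_a\frac{1-q^{m_a}}{1-q^{m_a-1}}=\frac{\prod_i(1-q^{d_i})}{(1-q)^{n+c+1}},$$
and so $\dim W_k=N_k$.

Consider the $N_k$ sections $bg^\gamma$ of $L^k$ satisfying (2). In each degree $j$, choose monomials realizing $\theta$ on the degree $j$ part of $W_k$. The corresponding minor of the matrix of Taylor coefficients of these sections is block triangular, by order of vanishing. Its diagonal blocks involve only leading forms, so its valuation is exactly $\theta(W_k)$.

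On the other hand, the sections $bg^\gamma$ are $O$-linear combinations of any basis $(\tau_i)$ of $H^0(X,L^k)$. By the first paragraph, the same minor has valuation at least $\sum v(\tau_i)$. ∎

## 3. A short digression into elimination theory

In this section $K=\kappa((t))$ and $O=\kappa[[t]]$, and $\mathrm{val}$ denotes the valuation of $K$. The *index* of one basis or lattice relative to another is the valuation of the transition determinant.

We use Cayley's theorem [GKZ, Chapter 3 and Appendix A]. It states that a resultant of homogeneous or multihomogeneous forms is the determinant of their Koszul complex in any large degree, taken with respect to monomial bases.

**Lemma 3.1.** *Let $h_1,\dots,h_m\in K[s_1,\dots,s_m]$ be forms of degrees $a_i$ with $\mathrm{Res}(h)\neq0$. Let $(b_\epsilon)$ be a monomial basis of $K[s]/(h)$. Let $I_k$ be the index of the basis $(b_\epsilon h^\gamma)$ of $K[s]_k$ relative to the monomials.*

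*Then all but finitely many coefficients of $\prod_i(1-q^{a_i})\sum_kI_kq^k$ equal $\mathrm{val}\,\mathrm{Res}(h)$. In particular*
$$I_k=\frac{\mathrm{val}\,\mathrm{Res}(h)}{\prod a_i}\,\frac{k^m}{m!}+O(k^{m-1}).$$

*Proof.* With respect to the bases $(b_\epsilon h^\gamma)$, the Koszul complex in large degree is an exact complex defined over $\mathbb Z$. It therefore has determinant $\pm1$. Change to monomial bases and apply Cayley's theorem. ∎

Let $f=(f_1,\dots,f_c)$ be quadratic forms over $K$ in $m\ge c$ variables. The discriminant $\mathrm{Disc}(f)$ vanishes exactly when $df$ has rank less than $c$ at some nonzero common zero of the $f_j$. It is irreducible, of degree $2^{c-1}\binom mc$ in each $f_j$ [B1]. For $m=c$ it is the resultant. Put
$$\rho(f)=\min_{\zeta_1,\dots,\zeta_c\in O^m}\mathrm{val}\,\mathrm{Res}\big(f(u_1\zeta_1+\dots+u_c\zeta_c)\big),$$
where the resultant is taken with respect to $u$. Thus $\rho(f)$ is the least valuation of a coefficient of the Chow form of $\{f=0\}$.

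**Theorem 3.2.** *If $\mathrm{Disc}(f)\ne0$, then*
$$\mathrm{val}\,\mathrm{Disc}(f)\ge\binom mc\rho(f).$$
*If $m\ge c+3$ and equality holds, then the span of $f$ has an integral basis whose reduction has nonzero discriminant.*

*Proof.* The case $m=c$ is trivial, so let $m>c$. The two sides change by the same amount under $GL_c(K)$. We may therefore assume that the $f_j$ are integral, with linearly independent reductions.

Let $V=\{f=0\}\subset\mathbb P^{m-1}_K$. Introduce variables $\lambda_1,\dots,\lambda_c$ and put $\xi_l=\partial(\lambda\cdot f)/\partial s_l$. The map $(s,\xi)$ embeds $V\times\mathbb P^{c-1}$ in the incidence variety $\{s\cdot\xi=0\}\subset\mathbb P^{m-1}\times\check{\mathbb P}^{m-1}$. Let $\Sigma_0$ be the special fibre of the closure of the image over $O$. It has dimension $m-2$.

Make a general change of coordinates by $GL_m(\kappa)$. Let $U_i$ be the span of the first $i$ basis vectors, and put $V_i=V\cap\mathbb P(U_i)$. By the theorems of Bertini and Kleiman, the following hold.

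(a) Each $V_i$ with $i>c$ is smooth of dimension $i-c-1$. The reduction of $V$ misses $\mathbb P(U_c)$. We have $\mathrm{val}\,\mathrm{Res}(f|_{U_c})=\rho:=\rho(f)$, and the reductions of the $f_j|_{U_c}$ are independent.

(b) For $i>c$, no point of $\Sigma_0$ has both $s\in U_i$ and $\xi\in U_{i-1}^\perp$. Indeed, these conditions define a subvariety of dimension $m-2$ in the incidence variety, which is homogeneous of dimension $2m-3$.

(c) For each $i$, the locus $\Sigma_0\cap\{s\in U_i\}$ has dimension at most $i-2$.

After a finite extension of $K$, the $2^c$ points of $V_{c+1}$ are rational. Points over $\bar K$ will always be represented by primitive integral vectors. Put
$$\|\lambda\|_p=\max_l|\xi_l(p,\lambda)|.$$
By (b), for $p\in V_i$ the maximum is attained with $l\le i-1$.

Fix a monomial basis $(b_\epsilon)$ of $K[s_1,\dots,s_c]/(f|_{U_c})$. For $i>c$, put
$$M_i(a,b)=\big(K[s_1,\dots,s_i]/(f|_{U_i})\big)_a\otimes K[\lambda]_b.$$
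This space has a *reference basis* consisting of the monomials $b_\epsilon\,s_{c+1}^{\alpha_{c+1}}\cdots s_i^{\alpha_i}\lambda^\beta$. They span a lattice $M_i^0(a,b)$. Define a second lattice by
$$\Lambda_i(a,b)=\{g\in M_i(a,b):\ |g(p,\lambda)|\le\|\lambda\|_p^b\ \text{ for all }p\in V_i(\bar K),\ \lambda\in\bar K^c\}.$$
Let $\ell_i(a,b)$ be its index relative to $M_i^0(a,b)$.

There is a constant $C$ such that
$$t^{Cb}M_i^0(a,b)\subset\Lambda_i(a,b)\subset t^{-C}M_i^0(a,b).\tag{3}$$
The first inclusion follows from the Nullstellensatz, because $df$ has rank $c$ along $V$. The second follows from Cramer's rule, applied at the $2^c$ points of $V_i$ above a general integral value of $(s_{c+1},\dots,s_i)$.

Finally put $D_i=\mathrm{val}\,\mathrm{Disc}(f|_{U_i})$, so that $D_c=\rho$.

*Step 1. The limit*
$$\omega_i=\lim_{b\to\infty}\frac{\ell_i(b,b)}{b\dim M_i(b,b)}$$
*exists, and*
$$D_i+D_{i-1}=\binom{i-1}{c-1}\rho+2^cc\binom{i-1}c\omega_i.\tag{4}$$

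Let $\mathcal R_i$ be the resultant of $f_1,\dots,f_c,\xi_1,\dots,\xi_{i-1}$ on $\mathbb P(U_i)\times\mathbb P^{c-1}$. At a common zero, Euler's identity gives $s_i\xi_i=0$. Hence, as a polynomial in $f$, the resultant $\mathcal R_i$ vanishes exactly where $\mathrm{Disc}(f|_{U_i})\,\mathrm{Disc}(f|_{U_{i-1}})$ does. Its total degree is
$$c\,2^{c-1}\binom{i-1}{c-1}+(i-1)2^c\binom{i-2}{c-1}=c\,2^{c-1}\left[\binom ic+\binom{i-1}c\right].$$
So $\mathcal R_i$ is a constant multiple of this product, and $\mathrm{val}\,\mathcal R_i=D_i+D_{i-1}$.

We now compute $\mathcal R_i$ from the Koszul complex in bidegree $(b,b)$, taking homology with respect to $f$ first. The Koszul complex of $f$ in degree $a$ resolves $(K[s_1,\dots,s_i]/(f))_a$. Give this quotient its reference basis, and let $\chi(a)$ be the valuation of the determinant of the augmented complex. Apply Lemma 3.1 to $(f,s_{c+1},\dots,s_i)$. It shows that for large $a$ the function $\chi(a)$ is a polynomial with leading term $\rho\,a^{i-c}/(i-c)!$.

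By (b), the elements of $\bigoplus_b\Lambda_i(b,b)$ are integral over $O[\xi_1,\dots,\xi_{i-1}]$. They lie in a finite reduced algebra over $K[\xi_1,\dots,\xi_{i-1}]$, so they form a finite module. The Koszul complex of $\xi_1,\dots,\xi_{i-1}$ on this module is therefore exact over $O$ in large degrees.

Writing $\nabla$ for the difference operator in $b$, we obtain for large $b$
$$\mathrm{val}\,\mathcal R_i=\nabla^{i-1}\left(\chi(b)\binom{b+c-1}{c-1}+\ell_i(b,b)\right).$$
Thus $\ell_i(b,b)$ is eventually a polynomial of degree at most $i-1$. Since
$$\dim M_i(b,b)\sim\frac{2^c\,b^{i-2}}{(i-c-1)!\,(c-1)!},$$
formula (4) follows.

*Step 2. For $i\ge c+2$ we have $\omega_i\ge\omega_{i-1}$.*

An element of $M_i(a,b)$ lies in $\Lambda_i(a,b)$ exactly when it extends to a section of $\mathcal O(a-b,b)$ on the normalized closure of $V_i\times\mathbb P^{c-1}$ in $\mathbb P^{m-1}_O\times\check{\mathbb P}^{m-1}_O$. By (c), $s_i$ vanishes on no component of the special fibre of this model. So if $s_i^ug\in\Lambda_i(b,b)$, then $g\in\Lambda_i(b-u,b)$. Filtering by powers of $s_i$ gives
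$$\ell_i(b,b)\ge\sum_{a\le b}\ell_{i-1}(a,b).\tag{5}$$

Fix $b$, and order the reference monomials of $M_{i-1}(\cdot,b)$ compatibly with multiplication by $s_{c+1},\dots,s_{i-1}$. For such a monomial $\mu$, let $o(\mu)$ be the least valuation of the leading coefficient of an element of $\Lambda_{i-1}$ with leading monomial $\mu$. Then
$$\ell_{i-1}(a,b)=\sum_\mu o(\mu),\qquad o(s_l\mu)\le o(\mu),$$
and $-C\le o(\mu)\le Cb$ by (3).

If a function on monomials does not increase under multiplication by variables, then its average in degree $a$ does not increase with $a$. To see this, count each pair $(s^\alpha,s_ls^\alpha)$ with weight $\alpha_l+1$. Applying this for each fixed $(\epsilon,\beta)$, we get
$$\frac{\ell_{i-1}(a,b)}{\dim M_{i-1}(a,b)}\ge\frac{\ell_{i-1}(b,b)}{\dim M_{i-1}(b,b)}-O(b/a)\qquad(c<a\le b).\tag{6}$$
The terms with $a\le\sqrt b$ in (5) are negligible, so (5) and (6) prove the claim.

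*Step 3. We have $2^cc\,\omega_{c+1}\ge2\rho$.*

For $p\in V_{c+1}$, let $\mathcal N_p\subset O[\lambda]_1$ be the lattice spanned by the linear forms $\xi_l(p,\cdot)$. Let $J(p)$ be its index, and let $J$ be the average of $J(p)$ over the $2^c$ points. For large $b$ we have $\Lambda_{c+1}(b,b)=\bigoplus_p\mathrm{Sym}^b\mathcal N_p$. Hence $\omega_{c+1}=J/c$.

By Lemma 3.1, the basis $(b_\epsilon s_{c+1}^uf^\gamma)$ of $K[s_1,\dots,s_{c+1}]_k$ has index
$$\frac{\rho\,k^{c+1}}{2^c(c+1)!}+O(k^c).$$
By (a), the points $p$ are integral in the chart $s_{c+1}=1$. So monomials have integral Taylor coefficients at these points. The index above is therefore at most the valuation of any maximal minor of the matrix of Taylor coefficients of our basis.

Use the coefficients of order $l$ for the basis elements with $|\gamma|=l$. If $k-2l\ge c$, all the $b_\epsilon$ occur, and we use all the points. For the boundedly many other values of $l$, we use a subset of the points on which the $b_\epsilon$ that occur have an invertible evaluation matrix.

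This minor is block triangular. Its $l$-th block is built from the fixed matrix $(b_\epsilon(p))$ and the maps $\mathrm{Sym}^l(df_p)$. By (b), $\mathrm{val}\det df_p=J(p)$ in our chart. So the minor has valuation
$$\sum_{l\le k/2}\frac lc\binom{l+c-1}{c-1}2^cJ+O(k^c)=\frac{J\,k^{c+1}}{2(c+1)!}+O(k^c).$$
Thus $2\rho\le2^cJ$, as claimed.

*Step 4. The inequality.* Put
$$D_i'=D_i-\binom ic\rho,\qquad E_i=\binom{i-1}c\big(2^cc\,\omega_i-2\rho\big),\qquad E_c=0.$$
Then $D'_c=0$, and (4) reads $D_i'+D_{i-1}'=E_i$. By Steps 2 and 3, the sequence $E_i$ is nonnegative and nondecreasing. Hence
$$D_m'=E_m-E_{m-1}+E_{m-2}-\cdots\ \ge\ E_m-E_{m-1}\ \ge\ 0.$$
The factors $\binom{i-1}c$ increase strictly, so $D_m'=0$ forces every $E_i$ to vanish.

*Step 5. The case of equality.* Suppose that $m\ge c+3$ and $D_m'=0$. Then $\omega_i=J/c$ for all $i$. We first show that all the lattices $\mathcal N_p$ coincide.

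Suppose they do not. Choose $p$ with $J(p)$ maximal, and $p'$ with $\mathcal N_{p'}\neq\mathcal N_p$. Diagonalize the two lattices simultaneously. This shows that, for some $\eta>0$ and all large $b$, the lattice $\mathrm{Sym}^b\mathcal N_p\cap\mathrm{Sym}^b\mathcal N_{p'}$ has index at least $(J/c+2\eta)\,b\dim K[\lambda]_b$.

The norm $\|\cdot\|_p$ is unchanged when $p$ moves in a small disc on the irreducible curve $V_{c+2}$. By Izumi's inequality, a form of degree $a$ bounded by $1$ on this disc is bounded by $|t|^{-C_1a}$ on the whole curve, with $C_1$ independent of $a$. The same holds at $p'$. Therefore
$$\Lambda_{c+2}(a,b)\subset t^{-C_1a-C}\,M^0_{c+2}(a,0)\otimes\big(\mathrm{Sym}^b\mathcal N_p\cap\mathrm{Sym}^b\mathcal N_{p'}\big).$$
So for $b$ large and $a/b$ small,
$$\ell_{c+2}(a,b)\ge(J/c+\eta)\,b\dim M_{c+2}(a,b).$$
Together with (5) and (6), this gives $\omega_{c+3}>J/c$, a contradiction.

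Next suppose that $J>0$. Since the lattices $\mathcal N_p$ coincide, there is a primitive $\lambda$ such that the reduction of $\lambda\cdot f|_{U_{c+1}}$ is singular at the reduction of every point of $V_{c+1}$. This reduced quadric is nonzero by (a). Hence, in suitable coordinates on $U_{c+1}$, all the points of $V_{c+1}$ satisfy $s_1\equiv0\bmod t$.

Replace $f|_{U_{c+1}}$ by $f(ts_1,s_2,\dots,s_{c+1})$. This increases $D_{c+1}$ by $c\,2^c\,\mathrm{val}(t)$. The Chow form is a product of linear forms, one for each point, so $\rho$ increases by $2^c\,\mathrm{val}(t)$. Thus $D'_{c+1}$, which was zero, becomes negative. This contradicts Step 4.

Hence $J=0$. Step 3 now gives $\rho=0$, and so $D_m=0$. ∎

For quadrics $\varphi$ over $\kappa$ and $\theta\in\mathbb N^m$, write $\varphi^\theta(s)=\varphi(t^{\theta_1}s_1,\dots,t^{\theta_m}s_m)$.

**Corollary 3.3.** *Let $\varphi_1,\dots,\varphi_c$ be quadrics over $\kappa$ in $m\ge c$ variables with nonzero discriminant. Then*
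$$\rho(\varphi^\theta)\le\frac{c\,2^c}m\sum_i\theta_i.$$
*If $m>c\ge2$, then equality holds only when all the $\theta_i$ are equal.*

*Proof.* The discriminant is $SL_m$-invariant of total degree $c\,2^{c-1}\binom mc$. Hence
$$\mathrm{val}\,\mathrm{Disc}(\varphi^\theta)=\binom mc\frac{c\,2^c}m\sum_i\theta_i,$$
and the inequality follows from Theorem 3.2. By the Hilbert–Mumford criterion, the last assertion says that $V=\{\varphi=0\}$ is Chow stable.

Let $m\ge c+3$ and suppose that equality holds. By Theorem 3.2, the limit of the linear system under the one-parameter subgroup $\theta$ defines a smooth complete intersection. This limit is invariant under $\theta$. Its group of projective automorphisms is finite [B2], so $\theta$ is constant.

Let $m=c+1$ or $m=c+2$. For $1\le j\le c$, Bézout's theorem shows that a linear space $\mathbb P^{j-1}$ meets $V$ in a scheme of length at most
$$2^{j-1}<\frac{2^cj}{c+1}.$$
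For $m=c+1$ this is the stability criterion for a set of points. For $m=c+2$ it says that the curve $V$ is linearly stable, and hence Chow stable by [M, Theorem 4.12]. ∎

## 4. Proofs of Theorems 1.1 and 1.2

We fix a divisorial valuation $v$, keep the notation of Section 2, and write $A=A(v)$.

### 4.1. Arbitrary multidegree

*Proof of Theorem 1.2.* Make a general substitution (1). For a nonzero form $h$, let $\nu(h)\in\mathbb N^n$ be its lexicographically smallest exponent. Let $\Gamma_k$ be the set of values of $\nu$ on homogeneous elements of $W_k$.

The set $\Gamma_k$ has $N_k$ elements, and the corresponding minor of $W_k$ is nonzero. Therefore
$$\theta(W_k)\le\sum_{\alpha\in\Gamma_k}\theta\cdot\alpha.$$
The sets $\Gamma_k$ form a graded semigroup, and $\Gamma_1$ contains $0$ and the unit vectors $\mathbf e_i$. Elements of $W_k$ have degree at most $2k$. By [LM, Proposition 2.1], the closed convex hull $\Delta$ of $\bigcup_k\Gamma_k/k$ has volume $\prod d_i/n!$.

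For $l\le e$, the forms $\varphi_1,\dots,\varphi_l$ have no nontrivial common zero on the general $l$-dimensional subspace $\{z_1=\dots=z_{n-l}=0\}$. So there is a constant $C$ such that, for every $q$, the restriction of $\mathfrak a^q$ to this subspace contains all forms of degree $j=m_lq+C$. In particular it contains $z_{n-l+1}^j$, so $j\,\mathbf e_{n-l+1}\in\Gamma_{j-q}$.

Letting $q\to\infty$, we see that $\Delta$ contains the simplex with vertices $0$ and $\mu_i\mathbf e_i$, where
$$\mu_{n-l+1}=\frac{m_l}{m_l-1}\quad(l\le e),\qquad\mu_i=1\quad(i\le n-e).$$
Since $\prod\mu_i=\prod d_i$, this simplex has the same volume as $\Delta$, and so equals $\Delta$. Hence $\Gamma_k$ contains all but $o(k^n)$ of the lattice points of $k\Delta$. Proposition 2.1 now gives
$$(n+1)S(v)\le\sum_i\mu_i\theta_i\le2A.$$
The remaining assertions follow from the facts recalled in Section 2. ∎

### 4.2. Quadrics

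From now on all the $d_i$ equal $2$, so that $e=c$ and $r=n+1-c$. Let
$$V=\{\varphi=0\}\subset\mathbb P^{n-1}_\kappa$$
be the scheme of lines through $\bar x$. The next lemma is a variant of Zak's theorem on tangencies.

**Lemma 4.1.** *The set*
$$Z=\{(\zeta,\lambda)\in V\times\mathbb P^{c-1}:\ \lambda\cdot d\varphi(\zeta)=0\}$$
*has dimension at most $c-2$. If $n\ge2c-1$, then $V$ has codimension $c$. Moreover, the restriction of $\varphi$ to a general subspace of codimension $c-1$ then has nonzero discriminant.*

*Proof.* In homogeneous coordinates over $\kappa$, the equations of $X$ are
$$F_i=x_0y_i+\varphi_i(z)+B_i(z,y)+C_i(y),$$
with $B_i$ bilinear and $C_i$ quadratic. For $(\zeta,\lambda)\in Z$, the point $(x_0,\zeta,0)$ lies on $X$. The differential of $\lambda\cdot F$ at this point has only $y$-components, namely
$$x_0\lambda+\lambda\cdot B(\zeta,\cdot).$$
These are $c$ sections of $\mathcal O(1,1)$ on a closed subset of $\mathbb P^n\times\mathbb P^{c-1}$ of dimension at least $\dim Z+1$. Since $X$ is smooth, they have no common zero. So $\dim Z+1<c$.

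A component of $V$ of dimension at least $n-c$ would lie in the image of $Z$. This is impossible when $n\ge2c-1$. Finally, a general linear space of codimension $c-1$ misses the image of $Z$, and Bertini's theorem applies. ∎

The same argument applies at any closed point, so every point of $X$ is regular when $n\ge2c-1$.

**Proposition 4.2.** *If $n\ge2c-1$, then*
$$(n+1)S(v)\le A+2^{-c}\rho(\varphi^\theta).$$

*Proof.* Work over $K=\kappa((t))$, and put $f=\varphi^\theta$ and $\rho=\rho(f)$. After a change of $s$ by $GL_n(\kappa)$, we may write $s=(s',s'')$ so that $\Pi=\{s'=0\}$ has dimension $c$ and $\mathrm{val}\,\mathrm{Res}(f|_\Pi)=\rho$. Let $(b_\epsilon)$ be a monomial basis of $K[s'']/(f|_\Pi)$.

The ring $K[s]/(f)$ now has two homogeneous bases. One is the basis $\mathcal B$ of Section 2, which is defined over $\kappa$. The other is $\mathcal B'=(s'^\alpha b_\epsilon)$. Let $\eta_j$ be the index of $\mathcal B'$ relative to $\mathcal B$ in degree $j$, and put $\eta(q)=\sum\eta_jq^j$.

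Multiplying by the $f^\gamma$ gives two bases of $K[s]_j$. Filtering by powers of $(f)$ shows that their relative index is the coefficient of $q^j$ in $\eta(q)/(1-q^2)^c$. We can also compute this index by comparing each basis with the monomials in $s$.

- The basis $(\mathcal B'f^\gamma)$ has index $2^{-c}\rho\,j^n/n!+O(j^{n-1})$, by Lemma 3.1.
- The basis $(\mathcal Bf^\gamma)$ is a $\kappa$-basis of $\kappa[z]_j$, so it has index $A\,j^n/n!+O(j^{n-1})$.

Similarly, the products $bf^\gamma$ with $\deg b+|\gamma|\le k$ give two bases of $W_k\otimes K$. Their relative index is the coefficient of $q^k$ in
$$\frac{\eta(q)}{(1-q)^{c+1}}=\frac{(1+q)^c}{1-q}\cdot\frac{\eta(q)}{(1-q^2)^c}.$$
By the two estimates above, this coefficient equals
$$(\rho-2^cA)\frac{k^{n+1}}{(n+1)!}+O(k^n).\tag{7}$$

We next find a maximal minor of small valuation for the basis $(s'^\alpha b_\epsilon f^\gamma)$ of $W_k\otimes K$. Its matrix of coefficients is block triangular with respect to the order in $s'$. For fixed $\alpha$ and fixed degree $j=\deg b_\epsilon+2|\gamma|$, the diagonal block consists of some of the rows of the matrix of the basis $(b_\epsilon f^\gamma|_\Pi)$ of $K[s'']_j$. Only degrees $j\le2(k-|\alpha|)$ occur.

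That matrix is integral. By Laplace expansion, any subset of its rows has a maximal minor whose valuation is at most that of the full determinant. By Lemma 3.1, the full determinant has valuation $2^{-c}\rho\,j^c/c!+O(j^{c-1})$. Summing over $j$ and $\alpha$, we obtain a minor of valuation at most
$$2\rho\,\frac{k^{n+1}}{(n+1)!}+O(k^n).\tag{8}$$

Subtracting (7) from (8) gives
$$\theta(W_k)\le(2^cA+\rho)\frac{k^{n+1}}{(n+1)!}+O(k^n).$$
Since $\dim W_k\sim2^ck^n/n!$, the result follows from Proposition 2.1. ∎

*Proof of Theorem 1.1.* Let $n\ge2c-1$, and make a general substitution (1). By Lemma 4.1, the restriction $\psi$ of $\varphi$ to $\{z_1=\dots=z_{c-1}=0\}$ has nonzero discriminant. This subspace has dimension $r\ge c$ and carries the weights $\theta'=(\theta_c,\dots,\theta_n)$.

Restricting to a subspace cannot decrease $\rho$. So Corollary 3.3 gives
$$2^{-c}\rho(\varphi^\theta)\le2^{-c}\rho(\psi^{\theta'})\le\frac cr(\theta_c+\dots+\theta_n)\le\frac crA.\tag{9}$$
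Since $r+c=n+1$, Proposition 4.2 yields $rS(v)\le A$. As $v$ was arbitrary, $R(X)=1$.

Now let $n\ge2c$, so that $r>c$, and suppose that $rS(v)=A$. Then equality holds throughout (9). By Corollary 3.3,
$$\theta_1=\dots=\theta_{c-1}=0,\qquad\theta_c=\dots=\theta_n=u>0,\qquad\rho(\varphi^\theta)=c\,2^cu.$$

The Chow form of $V$ has total degree $c\,2^c$ in the coordinates of $\zeta_1,\dots,\zeta_c$. So the last equality says that it does not involve the first $c-1$ coordinates of any $\zeta_i$. Hence the affine cone over $V$ is invariant under translation by
$$U=\{z_c=\dots=z_n=0\}.$$

By Lemma 4.1, the singular locus of $V$ has dimension at most $c-2<\dim V$. Thus the complete intersection $V$ is reduced, and its ideal is also invariant under translation by $U$. This ideal contains no linear forms, so the derivatives of the $\varphi_i$ along $U$ vanish. Therefore $Z\supset\mathbb P(U)\times\mathbb P^{c-1}$, which has dimension $2c-3>c-2$. This contradicts Lemma 4.1.

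So $A(v)>rS(v)$ for every $v$, and $X$ is K-stable. ∎

*Proof of Corollary 1.3.* By Ionescu and Russo [IR], $Y$ is a complete intersection of quadrics, the Grassmannian of lines in $\mathbb P^4$, or the spinor tenfold. The last two are homogeneous, as are linear spaces and smooth quadrics, so they are Kähler–Einstein. Theorem 1.1 covers all other cases. ∎

## References

[AZ1] H. Abban and Z. Zhuang, K-stability of Fano varieties via admissible flags, *Forum Math. Pi* 10 (2022).

[AZ2] H. Abban and Z. Zhuang, Seshadri constants and K-stability of Fano manifolds, *Duke Math. J.* 172 (2023).

[AGP] C. Arezzo, A. Ghigi and G. P. Pirola, Symmetries, quotients and Kähler–Einstein metrics, *J. reine angew. Math.* 591 (2006).

[B1] O. Benoist, Degrés d'homogénéité de l'ensemble des intersections complètes singulières, *Ann. Inst. Fourier* 62 (2012).

[B2] O. Benoist, Séparation et propriété de Deligne–Mumford des champs de modules d'intersections complètes lisses, *J. London Math. Soc.* 87 (2013).

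[B3] O. Benoist, Quelques espaces de modules d'intersections complètes lisses qui sont quasi-projectifs, *J. Eur. Math. Soc.* 16 (2014).

[BBJ] R. Berman, S. Boucksom and M. Jonsson, A variational approach to the Yau–Tian–Donaldson conjecture, *J. Amer. Math. Soc.* 34 (2021).

[BJ] H. Blum and M. Jonsson, Thresholds, valuations, and K-stability, *Adv. Math.* 365 (2020).

[Ca] J. Cable, Greatest lower bounds on Ricci curvature for Fano T-manifolds of complexity 1, *Bull. London Math. Soc.* 51 (2019).

[CDD] L. Campo, K. DeVleming and T. Duarte Guerreiro, K-stability of complete intersections, arXiv:2608.09293.

[CR] I. Cheltsov and J. Ross, K-stability of moduli spaces of rank-two bundles over curves, arXiv:2612.49442.

[CRZ] I. Cheltsov, Y. Rubinstein and K. Zhang, Basis log canonical thresholds, local intersection estimates, and asymptotically log del Pezzo surfaces, *Selecta Math.* 25 (2019).

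[CDS] X. Chen, S. Donaldson and S. Sun, Kähler–Einstein metrics on Fano manifolds I–III, *J. Amer. Math. Soc.* 28 (2015).

[F1] K. Fujita, A valuative criterion for uniform K-stability of ℚ-Fano varieties, *J. reine angew. Math.* 751 (2019).

[F2] K. Fujita, K-stability of Fano manifolds with not small alpha invariants, *J. Inst. Math. Jussieu* 18 (2019).

[GKZ] I. Gelfand, M. Kapranov and A. Zelevinsky, *Discriminants, Resultants, and Multidimensional Determinants*, Birkhäuser, 1994.

[Hu] Y. Hu, K-stability of a class of smooth Fano complete intersections, arXiv:2610.03311.

[IR] P. Ionescu and F. Russo, Manifolds covered by lines, defective manifolds and a restricted Hartshorne conjecture, *Amer. J. Math.* 135 (2013).

[LM] R. Lazarsfeld and M. Mustață, Convex bodies associated to linear series, *Ann. Sci. Éc. Norm. Supér.* 42 (2009).

[L1] C. Li, Greatest lower bounds on Ricci curvature for toric Fano manifolds, *Adv. Math.* 226 (2011).

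[L2] C. Li, K-semistability is equivariant volume minimization, *Duke Math. J.* 166 (2017).

[LX] K. Liu and H. Xu, Kähler–Einstein metrics on quartic hypersurfaces, arXiv:2611.38927.

[M] D. Mumford, Stability of projective varieties, *Enseign. Math.* 23 (1977).

[P] A. Pukhlikov, *Birationally Rigid Varieties*, Amer. Math. Soc., 2013.

[Sz] G. Székelyhidi, Greatest lower bounds on the Ricci curvature of Fano manifolds, *Compos. Math.* 147 (2011).

[T] G. Tian, K-stability and Kähler–Einstein metrics, *Comm. Pure Appl. Math.* 68 (2015).

[XZ] C. Xu and Z. Zhuang, Open problems in K-stability of Fano varieties, arXiv:2601.15576.

[Zh] Z. Zhuang, Birational superrigidity and K-stability of Fano complete intersections of index 1, *Duke Math. J.* 169 (2020).
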